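\documentclass[11pt]{article}
\usepackage[a4paper, total={6in, 8.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Auto}{\mathrm{Auto}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\title{\Large The odd character variety has Hamiltonian diffeomorphisms\\ far from every flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-1.5cm}

\begin{abstract}
Polterovich and Shelukhin conjectured that every closed symplectic manifold has Hamiltonian diffeomorphisms arbitrarily far, in Hofer's metric, from all autonomous ones. Earlier cases of this conjecture depend on an infinite fundamental group. It is proved here for the odd character variety of a surface of genus at least $2$, which is simply connected. It is also shown that the asymptotic cone of the Hamiltonian group of this manifold contains non-abelian free groups and, in genus at least $3$, that the extended mapping class group acts faithfully on this cone. The proofs use the Lagrangians associated to compression bodies, a normalized action functional, and, for the faithful action, the argument with normal subgroups and instanton homology due to Daemi and Scaduto.
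\end{abstract}

\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g\geq 2$, and identify $SU(2)$ with the unit quaternions. The odd character variety of $\Sigma_g$ is
\[
M_g=\{(A_1,B_1,\ldots,A_g,B_g)\in SU(2)^{2g}\;:\;[A_1,B_1]\cdots[A_g,B_g]=-1\}/SU(2).
\]
It is a closed, simply connected symplectic manifold of dimension $6g-6$ \cite{AB,New}, and $M_2$ is the intersection of two quadrics in $\mathbb{CP}^5$. An extension $\widehat\Gamma_g$ of the mapping class group by $H^1(\Sigma_g;\Z/2)$ acts on $M_g$ by symplectomorphisms. Daemi and Scaduto \cite{DS} showed that no non-trivial element of $\widehat\Gamma_g$ lands in the identity component $\Ham(M_g)$. This paper concerns the geometry of that component.

The Hofer norm $\|u\|$ of a Hamiltonian diffeomorphism $u$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over all Hamiltonians $H$ generating $u$. It defines a bi-invariant metric $d$. Let $\Auto(M)\subset\Ham(M)$ be the set of time-one maps of time-independent Hamiltonians. Polterovich and Shelukhin \cite{PS} conjectured that the distance to $\Auto(M)$ is unbounded for every closed symplectic manifold $M$. Let $\alpha^t$ and $\beta^t$ be the Hamiltonian flows on $M_g$ of the functions
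\begin{equation}\label{eq:functions}
\re A_1+\cdots+\re A_{g-1},\qquad \re B_1+\cdots+\re B_{g-1}.
\end{equation}
Our main result is the following.

\begin{theorem}\label{thm:main}
For $g\geq 2$ there is an $\epsilon>0$ such that $d(\beta^N\alpha^N,\Auto(M_g))\geq\epsilon N$ for all large $N$. In particular, the Polterovich--Shelukhin conjecture holds for $M_g$.
\end{theorem}

\noindent The conjecture was proved in \cite{PS} for surfaces of genus at least $4$ and their products with aspherical manifolds, using egg-beater maps. More general products were treated in \cite{PSS,Zhang}, surfaces of genus $2$ and $3$ by Chor \cite{Chor}, and the torus by Khanevsky \cite{Kha}. All of these manifolds have infinite fundamental group, and the proofs use it. To our knowledge, Theorem \ref{thm:main} gives the first simply connected examples.

The large-scale structure of Hofer's metric is recorded by its asymptotic cone. Fix a non-principal ultrafilter on the positive integers. Then $\Cone(M)$ is the group of sequences $(u_N)$ in $\Ham(M)$ with $\|u_N\|=O(N)$, modulo those for which $\|u_N\|/N$ has ultralimit zero. Free subgroups of $\Cone(M)$ were found in \cite{ten,Chor} for surfaces of genus at least $2$, again by means of non-contractible orbits.

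\begin{theorem}\label{thm:free}
For $g\geq 2$, the one-parameter subgroups $s\mapsto(\alpha^{Ns})$ and $s\mapsto(\beta^{Ns})$ define an embedding of the free product $\R\ast\R$ into $\Cone(M_g)$.
\end{theorem}

Every symplectomorphism $\phi$ acts on $\Ham(M)$ by conjugation, and hence on $\Cone(M)$. Following Lalonde and Polterovich \cite{LP}, call $\phi$ \emph{bounded} if $\|[\phi,u]\|$ is bounded independently of $u\in\Ham(M)$. Bounded maps, which include the Hamiltonian ones, act trivially on the cone. It is conjectured in \cite{LP} that a bounded map in the identity component is Hamiltonian, and the test for unboundedness given there asks that $\phi$ displace a suitable Lagrangian. We obtain a result in the other components. It includes the Torelli group, which acts trivially on the cohomology of $M_g$.

\begin{theorem}\label{thm:faithful}
For $g\geq 3$, the action of $\widehat\Gamma_g$ on $\Cone(M_g)$ is faithful. In particular, every non-trivial element of $\widehat\Gamma_g$ is unbounded.
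\end{theorem}

The strategy for Theorem \ref{thm:faithful} comes from \cite{DS}, which in turn adapts work of Clarkson \cite{Cla}. There, a mapping class is tested against the Lagrangians associated to compression bodies. The classes that the test misses form a normal subgroup, so it suffices to detect one well-chosen element in each normal subgroup. Here the same Lagrangians are used to measure Hofer distances, and they take over the role of the fundamental group. For Theorem \ref{thm:faithful} the well-chosen element gives an irreducible $3$-manifold, and it is detected by the non-vanishing theorem of Kronheimer and Mrowka \cite{KM} and the Atiyah--Floer isomorphism of \cite{DFL}. For Theorems \ref{thm:main} and \ref{thm:free} no gauge theory is needed. The functions \eqref{eq:functions} attain their extreme values on compression body Lagrangians that meet in single points. The periodic orbits of nearly maximal normalized action are forced to pass near these points, and we show that their indices all have the same parity.

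Two further ingredients are borrowed. One is the loop rotation argument of \cite{PS}. The other is the combination of action and index that is insensitive to cappings, as in \cite{Pol,Py,GG}. Related compositions of twists in plumbings of cotangent bundles are studied in \cite{GWX}, and unbounded Hofer distances between Lagrangian spheres in Liouville domains are studied in \cite{Daw}.

Section \ref{sec:background} collects the Floer theory that we need, Section \ref{sec:proofs} contains the proofs of the three theorems, and Section \ref{sec:further} lists some questions.

\section{Background on Floer homology}\label{sec:background}

Write $M=M_g$ and $r=g-1$. Floer complexes have coefficients in $\Z/2$. The minimal Chern number of $M$ is $2$, and $[\omega]=2\kappa\,c_1(M)$ for some $\kappa>0$ \cite{AB}. For a Hamiltonian $H$, set $|H|=\int_0^1\max|H_t|\,dt$. If $\|u\|<E$, then $u$ is generated by some $H$ with $|H|<E$ that vanishes near $t=0$ and $t=1$.

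The Floer complex of a non-degenerate $1$-periodic Hamiltonian $H$ is generated by the capped $1$-periodic orbits $\bar x$. We identify an orbit with its starting point $x$. Each generator has an action $\A(\bar x)=\int H\,dt-\int_{\rm cap}\omega$ and a Conley--Zehnder index $\mu(\bar x)$, and the differential lowers both. The parity of $\mu$ is determined by the sign of $\det(1-d\phi_H)$ at $x$ \cite{SZ}. A change of capping changes $\A$ by $\kappa$ times the change in $\mu$. Thus the \emph{reduced action}
\[
\rho(x)=\A(\bar x)-\kappa\,\mu(\bar x)
\]
depends only on $x$. If $K,L\subset M$ are closed simply connected Lagrangians, they are monotone with minimal Maslov number $4$, and $\HF(K,L)$ is defined as in \cite{Oh}. The reduced action of a Hamiltonian chord from $K$ to $L$ is defined by the same formula.

We use a version of $\rho$ that makes sense for trajectories that do not close up; compare \cite{Py}. Choose a compatible almost complex structure, and a unitary connection on $\det TM$ with Chern form $\omega/2\kappa$. A Lagrangian subspace $\Lambda\subset T_xM$ determines a unit vector in $(\det T_xM)^{\otimes 2}$. Let $m(H,\Lambda)\in\R$ be the number of turns made by the vector of $d\phi_H^t(\Lambda)$ for $0\leq t\leq 1$, relative to parallel transport. Turns are counted with the same sign convention as in $\mu$. Define
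\[
c(H,\Lambda)=\int_0^1H_t(\phi_H^t(x))\,dt-\kappa\,m(H,\Lambda).
\]

\begin{lemma}\label{lem:c}
The function $c$ has the following properties.
\begin{enumerate}
\item[(i)] It is continuous, and additive under concatenation of isotopies.
\item[(ii)] There is a constant $C$, depending only on $M$, such that $|\rho(x)-c(H,\Lambda)|\leq C$ for every non-degenerate orbit $x$ and every $\Lambda\subset T_xM$. The same holds for a chord from $K$ to $L$ starting at $x$, with $\Lambda=T_xK$ and with $C$ depending on $K$ and $L$.
\item[(iii)] If $H$ generates a loop on a connected invariant open set, then $c(H,\cdot)$ is constant there, and the constant is independent of the auxiliary choices. In particular, if $H$ and $H'$ have the same time-one map, then $c(H,\cdot)-c(H',\cdot)$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is clear. Given a capped orbit, let $\nu$ be the number of turns of $d\phi^t_H(\Lambda)$ in a trivialization over the capping. By Stokes' theorem $\kappa\nu=\kappa m-\int_{\rm cap}\omega$, so that $c=\A-\kappa\nu$. The difference $|\mu-\nu|$ is bounded in terms of $\dim M$, which gives (ii) for orbits.

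A capping of a chord is a strip joining it to a fixed reference path, with sides on $K$ and $L$. Since $\rho$ does not depend on the capping, we may take the sides to have bounded length. The same calculation then applies, with bounded contributions from the sides and the reference path.

In (iii), $\nu$ is an integer, the Maslov index of the linearized loop. Both $\nu$ and $\A$ are locally constant as the orbit and its capping vary continuously.
\end{proof}

The next result is the obstruction of Polterovich and Shelukhin \cite{PS}, in a form suited to contractible orbits. See \cite{PSS,Zhang} for loop rotation on manifolds that are not aspherical.

\begin{prop}\label{prop:rotation}
There is a constant $C$, depending only on $M$, with the following property. Suppose $d(u,\Auto(M))<E$, and let $x$ be a non-degenerate fixed point of $u^2$ with $u(x)\neq x$. Then there is a fixed point $y$ of $u^2$ such that
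\[
\det(1-d(u^2)_x)\cdot\det(1-d(u^2)_y)\leq 0,\qquad c(G,\Lambda_y)\geq c(G,\Lambda_x)-4E-C
\]
for every Hamiltonian $G$ generating $u^2$ and all Lagrangian subspaces $\Lambda_x\subset T_xM$, $\Lambda_y\subset T_yM$.
\end{prop}

\begin{proof}
The hypotheses persist under $C^\infty$-small perturbations of $u$, and the conclusion passes to limits. We may therefore assume that all fixed points of $u^2$ are non-degenerate. By Lemma \ref{lem:c}(iii) it suffices to treat one choice of $G$.

Write $u=\phi_F^1\circ\phi^1_{H'}$, where $F$ is autonomous, $|H'|<E$, and $H'$ vanishes near $t=0,1$. Then $u$ is generated by $H_t=F+H'_t\circ\phi_F^{-t}$, which we extend periodically in $t$. Set $G_t=2H_{2t}$ and $G^s_t=G_{t+s}$. Since $|G^s-2F|<2E$ for every $s$, we have $|G^s-G|<4E$.

Rotating loops by $s$ identifies the Floer complex of $G$ with that of $G^s$, for the rotated almost complex structure, and preserves action and index. Follow this by the continuation map from $G^s$ to $G$ along the linear homotopy, and call the result $R_s$. With constant data at $s=0$, we have $R_0=1$. Since $G^{1/2}=G$, we have
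\[
R_{1/2}(\bar x)=\bar x'+(\text{terms of smaller action}),
\]
where $\bar x'$ is a capping of the orbit of $u(x)$ and $\A(\bar x')=\A(\bar x)$. Counting continuation solutions with $s\in[0,1/2]$ as a parameter gives a chain homotopy
\[
R_{1/2}-1=\partial h+h\partial .
\]
By the energy inequality for continuation solutions, $h$ raises action by at most $4E$.

As $u(x)\neq x$, the generator $\bar x$ appears in $(R_{1/2}-1)\bar x$, and so it appears in $\partial h\bar x$ or in $h\partial\bar x$. In either case there is a generator $\bar y$ with $\mu(\bar y)=\mu(\bar x)\pm1$ and $\A(\bar y)\geq\A(\bar x)-4E$. The two determinants have opposite signs, and $\rho(y)\geq\rho(x)-4E-\kappa$. Now apply Lemma \ref{lem:c}(ii).
\end{proof}

\begin{prop}\label{prop:chord}
Let $K,L\subset M$ be closed simply connected Lagrangians with $\HF(K,L)\neq0$. There is a constant $C$ such that, for every Hamiltonian $H$, some $x\in K$ satisfies $\phi^1_H(x)\in L$ and $|c(H,T_xK)|\leq|H|+C$.
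\end{prop}

\begin{proof}
By compactness we may assume that $\phi_H^1(K)$ is transverse to $L$. The complex of capped chords is $\Z$-graded and finite-dimensional in each degree. Fix a non-zero homology class, of degree $n$ say, and let $\ell(H)$ be the smallest action level at which it is represented. This is the usual spectral invariant; see for example \cite{LZ}. It is the action of a capped chord of index $n$, and continuation maps give $|\ell(H)-\ell(H_0)|\leq|H-H_0|$ for a fixed $H_0$. This chord has reduced action $\ell(H)-\kappa n$, and Lemma \ref{lem:c}(ii) gives the claim.
\end{proof}

We now describe the Lagrangians to be used. Write $A=(A_1,\ldots,A_r)$ and $B=(B_1,\ldots,B_r)$. For $e\in\{\pm1\}^r$, set
\[
L_A(e)=\{A=e\},\qquad L_B(e)=\{B=e\}.
\]
We abbreviate the constant tuples by $\pm1$. Let $V$ be a handlebody in which the loops corresponding to $B_1,\ldots,B_g$ bound disks, and let $V^\circ$ be the compression body obtained by removing a neighborhood of the core of the last handle. The flat connections on two different $SO(3)$-bundles over $V^\circ$ give the disjoint Lagrangians
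\[
K_0=L_B(1),\qquad K_1=L_B(-1,1,\ldots,1),
\]
each diffeomorphic to $SU(2)^r$. They are called $L_2$ and $L_1$ in \cite[\S2]{DS}. The group $H^1(\Sigma_g;\Z/2)$ acts by changing the signs of the $A_i$ and $B_i$. All the $L_A(e)$ and $L_B(e)$ are images of $K_0$ under $\widehat\Gamma_g$, so they are Lagrangian too.

There are convenient coordinates near these submanifolds. The commutator map $SU(2)^2\to SU(2)$ is a submersion at $(\mathbf i,\mathbf j)$, and its fiber over $-1$ is the free $SO(3)$-orbit of this point. Choose a section $\mathfrak s$ over a small ball around $-1$, passing through $(\mathbf i,\mathbf j)$. Its image is a slice for the conjugation action. Put $\Pi=[A_1,B_1]\cdots[A_r,B_r]$. Setting $(A_g,B_g)=\mathfrak s(-\Pi^{-1})$ identifies
\[
U=\{(A,B)\in SU(2)^{2r}\;:\;\Pi\text{ is close to }1\}
\]
with an open subset of $M$ that contains every $L_A(e)$ and $L_B(e)$. In particular, $L_A(e)$ and $L_B(e')$ meet transversely in one point.

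By Goldman's formula \cite{Gol}, after scaling $\omega$ the flows of $\re A_i$ and $\re B_i$ are, respectively,
\begin{equation}\label{eq:goldman}
B_i\mapsto B_i\exp(\pm t\im A_i),\qquad A_i\mapsto A_i\exp(\mp t\im B_i),
\end{equation}
with all other entries unchanged. The signs depend on conventions and will not matter. These flows preserve $\Pi$, so the same formulas hold in the coordinates on $U$.

The gauge-theoretic input is the following.

\begin{theorem}[\cite{KM,DFL,DS}]\label{thm:nonvanishing}
Suppose that $\eta\in\widehat\Gamma_g$ maps into the Torelli group, and that the Heegaard splitting $V\cup_\eta\overline V$ is irreducible. Then $\HF(K_1,\eta K_0)\neq0$.
\end{theorem}

\noindent Indeed, let $Y_\eta$ be obtained from two copies of $V^\circ$ by gluing with $\eta$ along $\Sigma_g$ and with the identity along the torus boundary. It is irreducible by \cite[Lemma 3.3]{DS}. Its $SO(3)$-bundle is non-trivial on the torus, so its instanton homology has positive rank \cite[Theorem 7.21]{KM}. By \cite{DFL}, as quoted in \cite[Theorem 2.3]{DS}, the integral Lagrangian Floer homology has positive rank as well. It is therefore non-zero with $\Z/2$ coefficients. Another approach to such intersection results, which avoids \cite{DFL}, is given in \cite{DS2}.

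\begin{prop}\label{prop:normal}
Let $g\geq3$. Every non-trivial normal subgroup $\mathcal N\subset\widehat\Gamma_g$ contains an element $\eta$ with $\HF(\eta K_0,K_1)\neq0$ and $\HF(\eta K_1,K_0)\neq0$.
\end{prop}

\begin{proof}
We follow \cite[\S3]{DS}. Suppose first that $\mathcal N\subset H^1(\Sigma_g;\Z/2)$. The mapping class group is transitive on non-zero classes, so $\mathcal N$ contains the element $\eta$ that changes the sign of $B_1$. It exchanges $K_0$ and $K_1$, and both groups in the statement are isomorphic to $\HF(K_0,K_0)$. This ring is non-zero, because $\HF(K_0,L_A(1))=\Z/2$ is a unital module over it.

Otherwise the image of $\mathcal N$ in the mapping class group is non-trivial. It then contains a pseudo-Anosov element of the Torelli group \cite[Prop.~2.3]{Cla}. A conjugate of a power of this element gives an irreducible Heegaard splitting, by \cite[Lemma 4.7]{Cla} and \cite{Hem,AS}. Lift it to $\eta\in\mathcal N$. The splitting defined by $\eta^{-1}$ is also irreducible, so Theorem \ref{thm:nonvanishing} applies to both $\eta$ and $\eta^{-1}$. Since $\HF(K,L)$ is dual to $\HF(L,K)$ and is invariant under symplectomorphisms, the claim follows.
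\end{proof}

\section{Proofs of theorems}\label{sec:proofs}

We begin by computing the growth of $c$ along the flows \eqref{eq:goldman}. Define
\[
Q(\theta)=\cos\theta-\left(\tfrac\pi2-\theta\right)\sin\theta,\qquad 0\leq\theta\leq\pi.
\]
Since $Q'(\theta)=-(\frac\pi2-\theta)\cos\theta$, this function decreases strictly from $Q(0)=1$ to $Q(\pi)=-1$.

\begin{lemma}\label{lem:growth}
Let $Z$ be one of the $A_i$ or $B_i$, and define $\theta:M\to[0,\pi]$ by $\re Z=\cos\theta$. Then
\[
c(t\re Z,\Lambda)=t\,Q(\theta(x))+o(|t|)\qquad\text{as }|t|\to\infty,
\]
uniformly over all $x\in M$ and all Lagrangian subspaces $\Lambda\subset T_xM$.
\end{lemma}

\begin{proof}
The set $\{0<\theta<\pi\}$ is connected, as its complement has codimension $3$. On it, $\theta$ generates a $2\pi$-periodic flow $\gamma^\tau$, by \eqref{eq:goldman}. Lemma \ref{lem:c}(iii) gives a constant $\theta_0$ with $c(2\pi\theta,\cdot)=2\pi\theta_0$. Changing the sign of $Z$ is a symplectomorphism that replaces $\theta$ by $\pi-\theta$, and $c(2\pi(\pi-\theta),\cdot)=2\pi(\pi-\theta_0)$. Hence $\theta_0=\pi/2$. Thus over one period of $\gamma$ at $x$, the term $-\kappa m$ equals $2\pi(\frac\pi2-\theta(x))$.

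We first prove the estimate for fixed $x$ and $\Lambda$. Suppose $0<\theta(x)<\pi$. The derivative at $x$ of the time-$t$ flow of $\cos\theta$ is $d\gamma^\tau_x\circ(1+tS)$, where
\[
\tau=-t\sin\theta(x),\qquad S(v)=-\cos\theta(x)\,d\theta(v)\,X_\theta,
\]
and $X_\theta$ is the vector field of $\gamma$. The path $(1+tS)\Lambda$ makes a bounded number of turns, since the complex determinant of $1+tS$ applied to a basis of $\Lambda$ is a nowhere vanishing polynomial in $t$. Therefore
\[
c(t\re Z,\Lambda)=t\cos\theta(x)+\tau\left(\tfrac\pi2-\theta(x)\right)+O(1)=t\,Q(\theta(x))+O(1).
\]
If $Z=\pm1$ at $x$, then $x$ is a fixed point, and by \eqref{eq:goldman} the linearized flow again has the form $1+tS$. So $c=\pm t+O(1)$, as required.

For uniformity, lift the flow to the bundle of Lagrangian Grassmannians, which is compact. The quantity $c(t\re Z,\Lambda)-tQ(\theta(x))$ is the integral of a continuous function along the lifted trajectory, and we have shown that all of its time averages tend to zero. By Birkhoff's theorem this function has integral zero against every invariant probability measure. If the convergence were not uniform, a limit of averages over long trajectories would be an invariant measure with non-zero integral.
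\end{proof}

Fix an even number $\ell\geq2$ and non-zero real numbers $s_1,\ldots,s_\ell$, with indices taken modulo $\ell$. Put $\psi_j=\alpha^{Ns_j}$ for $j$ odd and $\psi_j=\beta^{Ns_j}$ for $j$ even, and consider
\begin{equation}\label{eq:word}
w_N=\psi_\ell\circ\cdots\circ\psi_1.
\end{equation}
When discussing the $j$-th factor, we write $(X,Y)=(A,B)$ for $j$ odd and $(X,Y)=(B,A)$ for $j$ even. On $U$ we then have
\[
\psi_j(X,Y)=(X,\,Y\exp(t_j\im X)),\qquad t_j=\pm Ns_j,
\]
where operations on tuples are componentwise. Let $e_j$ be the sign of $s_j$, let $L_j=\{X=e_j\}$, and let $o_j$ be the point in which $L_{j-1}$ and $L_j$ meet.

The orbits of $w_N$ near these points are degenerate, and we correct this with a modification of bounded Hofer norm. Choose a Hamiltonian diffeomorphism $\sigma_j$, independent of $N$, which preserves $L_j$ and acts on it by $Y\mapsto Y\mathbf i$. To obtain one, lift an isotopy from the identity to this translation to $T^*L_j$, and cut off its Hamiltonian in a Weinstein neighborhood. Set
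\[
\Phi_j=\sigma_j\circ\psi_j,\qquad\Phi=\Phi_\ell\circ\cdots\circ\Phi_1.
\]
By bi-invariance, $d(\Phi,w_N)\leq\sum\|\sigma_j\|$. A fixed point $p_1$ of $\Phi$ determines points $p_{j+1}=\Phi_j(p_j)$. Call it \emph{$\delta$-special} if each $p_j$ is within distance $\delta$ of $o_j$.

\begin{lemma}\label{lem:special}
There is a $\delta>0$, independent of $N$, such that the following hold.
\begin{enumerate}
\item[(a)] For each $N$, the $\delta$-special fixed points of $\Phi$ are non-degenerate, and $\det(1-d\Phi)$ has the same sign at all of them.
\item[(b)] Each $\delta$-special fixed point has a label $(k_1,\ldots,k_\ell)\in(\Z^r)^\ell$, where $k_j$ is determined by $p_j$ and $\Phi_j$. Every given label occurs for all large $N$, at a fixed point for which $p_j\to o_j$ as $N\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the coordinates $(x,y)=(\im X,\im Y)\in\R^{3r}\times\R^{3r}$ near $o_j$, and write $(x',y')$ for the corresponding coordinates near $o_{j+1}$. There $L_j=\{y'=0\}$. Since $\sigma_j$ preserves $L_j$, the functions $\im X\circ\sigma_j^{-1}$ and $x'$ also form a coordinate system near $o_{j+1}$. Hence there are smooth maps $f_j$ and $\zeta_j$, independent of $N$, such that the equation $\sigma_j(X,Y')=(x',y')$ is locally equivalent to
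\[
y'=f_j(x,x'),\qquad Y'=\zeta_j(x,x'),\qquad\text{where }x=\im X.
\]
We have $f_j(0,x')=0$, and $\zeta_j(0,\cdot)$ is a local diffeomorphism with $\zeta_j(0,0)=e_{j+1}\mathbf i^{-1}$. Set $\Theta_j(y,x,x')=Y^{-1}\zeta_j(x,x')$, where $Y$ is the tuple near $e_{j-1}$ with imaginary part $y$. Then $\Phi_j(x,y)=(x',y')$ is equivalent to
\[
\exp(t_jx)=\Theta_j(y,x,x'),\qquad y'=f_j(x,x').
\]
At the origin, each component of $\Theta_j$ is $\pm\mathbf i$, and $\partial\Theta_j/\partial x'$ is invertible.

An element of $SU(2)$ near $\pm\mathbf i$ can be written as $\exp(\vartheta n)$ with $|n|=1$ and $\vartheta$ near $\pi/2$. Its logarithms are the vectors $(\vartheta+2\pi k)n$ with $k\in\Z$. This gives smooth branches $\log_k$, and we use the same notation for tuples $k\in\Z^r$. They satisfy
\begin{equation}\label{eq:log}
\|D\log_k\|\leq C\,|\log_k|,\qquad\det D\log_k>0,
\end{equation}
with $C$ independent of $k$. The second statement holds because the Jacobian of $\exp$ at $v$ is $\sin^2|v|/|v|^2$. So the $\delta$-special fixed points are the small solutions of
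\begin{equation}\label{eq:system}
x_j=t_j^{-1}\log_{k_j}\Theta_j(y_j,x_j,x_{j+1}),\qquad y_{j+1}=f_j(x_j,x_{j+1})\qquad(j\in\Z/\ell)
\end{equation}
for some $k_j\in\Z^r$. This defines the label, since $k_j$ is read off from $t_jx_j$.

Fix a label and use the second equation to eliminate the $y_j$. For large $N$ the first equation is a fixed point problem for a contraction of a small ball, and its solution is $O(1/N)$. This proves (b).

For (a), linearize \eqref{eq:system} at any $\delta$-special fixed point. With $(v_j,z_j)$ denoting the variation of $(x_j,y_j)$, the graph of $d\Phi_j$ is given by
\begin{equation}\label{eq:linear}
v_j=T_j(P_jz_j+P_j'v_j+P_j''v_{j+1}),\qquad z_{j+1}=S_jv_j+S_j'v_{j+1}.
\end{equation}
Here $T_j=t_j^{-1}D\log_{k_j}$, and the other matrices are the partial derivatives of $\Theta_j$ and $f_j$. These lie in small balls around their values at the origin, and $P_j''$ is invertible throughout its ball. By \eqref{eq:log} and \eqref{eq:system} we have $\|T_j\|\leq C|x_j|\leq C'\delta$. Moreover $\det T_j$ has the sign of $t_j^{3r}$, whatever the label.

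Let $\mathcal P$ be the set of all collections of matrices satisfying these conditions. It is connected. At each point of $\mathcal P$ the matrix $T_jP_j''$ is invertible, so \eqref{eq:linear} defines a linear map $(v_j,z_j)\mapsto(v_{j+1},z_{j+1})$. The composite of these $\ell$ maps has no non-zero fixed vector when $\delta$ is small. Indeed, a cyclic solution of \eqref{eq:linear} satisfies $\max|z_j|\leq C''\max|v_j|$ by the second equation, and then $\max|v_j|\leq C'''\delta\max|v_j|$ by the first. Thus the determinant of $1$ minus the composite is a continuous, nowhere zero function on $\mathcal P$. This proves (a).
\end{proof}

\begin{prop}\label{prop:words}
For every word \eqref{eq:word} there is an $\epsilon>0$ such that $d(w_N,\Auto(M))\geq\epsilon N$ for all large $N$.
\end{prop}

\begin{proof}
It suffices to prove this for $u=\Phi$. The map $u^2$ is the result of the same construction applied to the sequence $s_1,\ldots,s_\ell,s_1,\ldots,s_\ell$. Let $\delta$ be given by Lemma \ref{lem:special} for this doubled sequence.

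Each $\psi_j$ is the composite of the commuting flows of $\re X_1,\ldots,\re X_r$ for time $Ns_j$, and these flows preserve $X$. Let $G$ generate $u^2$ by concatenating all of these flows with fixed isotopies to the $\sigma_j$. The latter contribute a bounded amount to $c$. Consider a fixed point $p_1$ of $u^2$, and define $\theta_{ji}\in[0,\pi]$ by $\re X_i(p_j)=\cos\theta_{ji}$. Lemmas \ref{lem:c}(i) and \ref{lem:growth} give
\begin{equation}\label{eq:total}
c(G,\Lambda)=N\sum_{j=1}^{2\ell}\sum_{i=1}^rs_jQ(\theta_{ji})+o(N),
\end{equation}
uniformly over all fixed points $p_1$ and all $\Lambda\subset T_{p_1}M$.

The double sum is at most $\mathsf S=r\sum_{j=1}^{2\ell}|s_j|$. Since $Q$ is strictly decreasing, if the sum is close to $\mathsf S$ then $X(p_j)$ is close to $e_j$ for every $j$. In that case $p_j$ and $\psi_j(p_j)$ are close to $L_j$, uniformly in $N$. As $\sigma_j$ preserves $L_j$, the point $p_{j+1}$ is then close to both $L_j$ and $L_{j+1}$, and hence to $o_{j+1}$. So there is an $\epsilon_0>0$, independent of $N$, such that every fixed point which is not $\delta$-special satisfies
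\begin{equation}\label{eq:gap}
c(G,\Lambda)\leq N(\mathsf S-\epsilon_0)+o(N).
\end{equation}

Choose a label with $k_1\neq k_{\ell+1}$, and for large $N$ let $x$ be a $\delta$-special fixed point of $u^2$ with this label, as in Lemma \ref{lem:special}(b). Then $u(x)\neq x$, and \eqref{eq:total} gives $c(G,\Lambda_x)=N\mathsf S+o(N)$. Suppose $d(u,\Auto(M))<E$, and let $y$ be the fixed point supplied by Proposition \ref{prop:rotation}. By Lemma \ref{lem:special}(a) it is not $\delta$-special, so \eqref{eq:gap} applies to it. We conclude that $4E\geq\epsilon_0N-o(N)$, and we may take $\epsilon=\epsilon_0/5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:words} with $\ell=2$ and $s_1=s_2=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
The kernel of $\R\ast\R\to\Cone(M)$ is a normal subgroup. Suppose that it is non-trivial. Then it contains an element that is not conjugate into either factor: if it contains a non-zero element of one factor, take the commutator with a non-zero element of the other. After conjugating, this element is an alternating word of even length, and it maps to the class of a sequence $(w_N)$ as in \eqref{eq:word}. The identity is autonomous, so Proposition \ref{prop:words} gives $\|w_N\|\geq\epsilon N$ for large $N$. This is a contradiction.
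\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:faithful}]
The elements of $\widehat\Gamma_g$ that act trivially on $\Cone(M)$ form a normal subgroup. By Proposition \ref{prop:normal}, it suffices to show that $\eta$ acts non-trivially whenever $\HF(\eta K_0,K_1)$ and $\HF(\eta K_1,K_0)$ are both non-zero.

Since $K_0$ and $K_1$ are disjoint, there is a function $F$ equal to $0$ near $K_0$ and to $1$ near $K_1$. Let $f^t$ be its flow, and consider
\[
u_N=f^{-N}\circ\eta\circ f^N\circ\eta^{-1}.
\]
Let $G$ generate $u_N$ by concatenating the flows of $NF\circ\eta^{-1}$ and $-NF$. The first flow is the identity near $\eta K_0\cup\eta K_1$, and the second is the identity near $K_0\cup K_1$. Hence a point $x\in\eta K_0$ with $u_N(x)\in K_1$ lies in $\eta K_0\cap K_1$, and there $c(G,\cdot)=-N$. Similarly, at a point $x\in\eta K_1$ with $u_N(x)\in K_0$ we have $c(G,\cdot)=N$.

Let $H$ be any Hamiltonian generating $u_N$. By Lemma \ref{lem:c}(iii), $c(H,\cdot)=c(G,\cdot)+b$ for some constant $b$. Proposition \ref{prop:chord}, applied to the pairs $(\eta K_0,K_1)$ and $(\eta K_1,K_0)$, gives
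\[
|b-N|\leq|H|+C,\qquad|b+N|\leq|H|+C,
\]
where $C$ depends only on $\eta$. Thus $|H|\geq N-C$, and so $\|u_N\|\geq N-C$. It follows that $\eta$ moves the element $(f^N)$ of $\Cone(M)$.
\end{proof}

\section{Further questions}\label{sec:further}

Our results concern the manifolds $M_g$, and they do not decide the conjecture of \cite{PS} in general. The method has a definite limitation. It relies on long bars in the Floer barcode, and these are absent when the quantum cohomology is semisimple \cite{She}, as it is for projective spaces.

For surfaces of large genus, it is shown in \cite{PS} that the distance to the set of $k$-th powers is also unbounded. That proof isolates a small number of orbits in a free homotopy class. The reduced actions of our special orbits are too closely spaced to be isolated in this way.

\begin{problem}
For $k\geq2$, is the Hofer distance to the set of $k$-th powers unbounded on $\Ham(M_g)$?
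\end{problem}

Lemma \ref{lem:special} uses that consecutive Lagrangians meet in a single point. For two arbitrary compression bodies the relevant orbits have both parities, and one would like to replace the parity argument by Theorem \ref{thm:nonvanishing}. This suggests the following.

\begin{problem}
Let $\gamma$ and $\gamma'$ be simple closed curves on $\Sigma_g$ which cannot be made disjoint. Do the flows of their trace functions generate a copy of $\R\ast\R$ in $\Cone(M_g)$?
\end{problem}

Finally, Theorem \ref{thm:faithful} says nothing about symplectomorphisms outside the group generated by $\widehat\Gamma_g$ and $\Ham(M_g)$, and it leaves out genus $2$.

\begin{problem}
For $g\geq2$, is every bounded symplectomorphism of $M_g$ Hamiltonian?
\end{problem}

\end{document}
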